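\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\pair}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

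\begin{document}

\title[Generic growth on compact surfaces]{Generic growth for the Euler and SQG equations on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behaviour of Euler--Arnold equations on the group of area-preserving diffeomorphisms of a compact surface. Our main result establishes Yudovich's conjecture, in the sense of Baire category, on every compact surface with or without boundary: for a dense $G_\delta$ set of initial vorticities in $W^{1,p}$, $2<p<\infty$, the vorticity gradient is unbounded in time. The corresponding statement holds in all Sobolev spaces of high order. On closed surfaces, it extends in these spaces to the SQG equation and to general elliptic pseudo-differential inertia operators. The proof rests on the action of the inertia operator on waves which follow the level curves of the vorticity.
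\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show that a typical motion of an ideal fluid on a compact surface creates arbitrarily small scales, whatever the metric, the topology and the boundary of the surface. All surfaces are smooth, connected, oriented and Riemannian. We will prove the following statement.

\begin{thm*}[Generic Growth for the Euler Equation]
Let $M$ be a compact surface, with or without boundary. Let $\cX$ be $W^{1,p}(M)$ with $2<p<\infty$, or $H^s(M)$ with $s>10$, restricted to functions of mean zero if $M$ is closed. Fix the harmonic part of the initial velocity. Then the initial vorticities for which the solution of the Euler equation satisfies
\[
\sup_{t\ge0}\norm{\omega(t)}_{\cX}=\infty
\]
form a dense $G_\delta$ subset of $\cX$.
\end{thm*}

The $L^p$ norm of the vorticity is conserved, so in $W^{1,p}$ it is the gradient that grows. In the spaces $H^s$, our argument uses little more than the ellipticity of the relation between vorticity and stream function. It therefore gives a second result.

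\begin{thm*}[Generic Growth for Pseudo-differential Inertia Operators]
Let $M$ be a closed surface. Let $A$ be a real, symmetric, invertible, classical pseudo-differential operator of order $r\ge1$ with positive principal symbol, and let $s>2r+6$. Then, for a dense $G_\delta$ set of initial data in $H^s(M)$, the solution of
\[
\partial_t\theta+\nabla^\perp A^{-1}\theta\cdot\nabla\theta=0
\]
is unbounded in $H^s(M)$ on its maximal forward interval of existence.
\end{thm*}

The surface quasi-geostrophic (SQG) equation is the case where $A=(-\Delta)^{1/2}$ on functions of mean zero. Both theorems imply that no steady state is Lyapunov stable in the spaces considered.

\subsection*{Context of the result}

Since the work of Arnold~\cite{Arn} and Ebin--Marsden~\cite{EM}, the Euler equation is understood as a geodesic equation on a group of diffeomorphisms. Changing the inertia operator leads to the SQG equation and its generalizations~\cite{Was,BHMP}. In 1974, Yudovich conjectured that vorticity gradients grow without bound for a ``substantial set'' of ideal flows, dense enough to destabilize every steady flow, see~\cite{Yud,MSY,DE}. For a long time, growth was obtained by means of boundary effects, symmetries or a nearby stable state~\cite{Nad,MSY,Den,KS,Zla,DEJ}; see~\cite{CFQ} for recent examples on the sphere.

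The closest earlier work is that of Alazard and Said~\cite{AS}. They proved the conjecture on the flat torus, in the Baire formulation adopted here, in $W^{1,p}$ for $p>2$, in $C^1$ and in $H^s$ for $s>1$. They also treated Sobolev data on the plane. Their proof shows, by exact virial identities, that the differential of the Lagrangian flow is unbounded for \emph{every} non-zero vorticity, and they indicate that their approach can be adapted to bounded domains. That Lagrangian statement is, however, false on a general surface, as the rigid rotations of a disc or of a round sphere show. We will prove instead that bounded Lagrangian flows cannot persist under perturbation.

For the SQG equation, the existence of even one unbounded solution was posed as a problem in~\cite{Kis}. Large finite growth was obtained in~\cite{KN}, and unbounded growth for special classes of data in~\cite{HK,DEJ}. We know of no earlier genericity theorem for this equation, nor for the Euler equation on a general surface.

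Our results have limits. They give no rate of growth, and they do not decide whether a solution of the SQG equation blows up in finite time. The lower bounds on $s$ come from the method. As in~\cite{AS}, growth is measured in the norm which defines genericity.

\subsection*{Strategy of the proof}

On closed surfaces, one of our tools is a theorem of Bauer, Bruveris, Cismas, Escher and Kolev~\cite{BBCEK}. In Lagrangian coordinates, the inertia operator is replaced by its conjugate $A_\varphi=R_\varphi AR_\varphi^{-1}$, where $R_\varphi f=f\circ\varphi$. The derivative of $A_\varphi$ with respect to $\varphi$ is given by the commutator $[\nabla_u,A]$, which has the same order as $A$. As a consequence, $A_\varphi$ depends smoothly, in operator norm, on a diffeomorphism of finite regularity. In~\cite{BBCEK}, this yields well-posedness. We use it to obtain high frequency asymptotics which are uniform along a whole bounded orbit.

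By Baire's theorem, it is enough to exclude a ball of initial data with uniformly bounded orbits. The flows issued from such a ball are uniformly bi-Lipschitz. This reduction follows Koch~\cite{Koc}, Hani~\cite{Han} and~\cite{AS}, and the commutator property extends it to the order $r=1$.

The main step is to contradict the bi-Lipschitz bound. We add to the datum a small wave of frequency $\lambda$ whose crests are level curves of $\theta$. To leading order, the conjugated inertia operator multiplies such a wave by a positive function. The wave therefore drifts along the level curves, relative to the fluid, always in the same direction and at a speed of order $\lambda^{-r}$. This is the familiar one-way propagation of long Rossby waves~\cite{Ped}. The total amplitude of the wave is a conserved quantity, so it cannot die out. We show that its continual transport must be balanced by an unbounded twisting of the flow. The idea of using high frequencies of the vorticity to force secular growth of the flow goes back to Shnirelman~\cite{Shn}, and the role of twisting is developed in~\cite{DEJ}.

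In $W^{1,p}$, a small vortex can replace the wave. There we localize the dilation identity of Shankar~\cite{Sha}, in the form given in~\cite{AS}.

\subsection*{Outline}

Section~\ref{sec:notations} introduces the equations and recalls the known results that we need. Section~\ref{sec:conjugates} describes the action of the inertia operator on oscillating functions. The bi-Lipschitz bound is derived in Section~\ref{sec:flow}. It is contradicted in Section~\ref{sec:twist} for $H^s$ and in Section~\ref{sec:vortex} for $W^{1,p}$. The main theorems follow in Section~\ref{sec:generic}. Appendix~\ref{sec:appendix} contains a non-stationary phase estimate.

\section{Notations and background material}
\label{sec:notations}

Let $J$ be the rotation by a right angle. We set $X_f=\nabla^\perp f:=-J\nabla f$ and $\{f,g\}:=\nabla_{X_f}g$. The pairing $\pair fg:=\int_Mfg$ is bilinear, also for complex functions.

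\subsection{The equations}

We consider two situations.
\begin{enumerate}
\item[(I)] $M$ is closed and $A$ is as in the second theorem of the introduction. We denote its principal symbol by $a$.
\item[(II)] $M$ has a boundary and $A=-\Delta$ with the Dirichlet condition. Here $r=2$ and $a=\abs{\,\cdot\,}^2$.
\end{enumerate}
In both cases, $A^{-1}$ maps $H^\sigma$ to $H^{\sigma+r}$ for $\sigma\ge0$. Let $\cH$ be a finite dimensional space of smooth, divergence-free vector fields tangent to $\partial M$, and let $B:L^2(M,TM)\to\cH$ be linear and bounded. We study the system
\begin{equation}\label{eq:system}
D_t\theta=0,\qquad u=X_\psi+h,\qquad\psi=A^{-1}\theta,\qquad\dot h=B(\theta u),
\end{equation}
where $D_t:=\partial_t+\nabla_u$. The value $h(0)\in\cH$ is fixed throughout. The flow $\varphi_t$ of $u$ preserves area, and $\theta(t)=\theta_0\circ\varphi_t^{-1}$.

\begin{rem}\label{rem:examples}
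The second theorem of the introduction concerns $\cH=0$. The Euler equation is obtained as follows. Take $\theta=\omega$ and $A=-\Delta$; if $M$ is closed, add to $A$ the projection on constants and let $\theta$ have mean zero. Let $\cH$ be the space of harmonic fields tangent to $\partial M$, and let $Bv$ be the orthogonal projection of $-Jv$ on $\cH$. Then $h$ stays bounded, by conservation of energy.
\end{rem}

\subsection{The Cauchy problem}

From now on, $s>2r+6$. The phase space $\cX$ is $H^s(M)$ or, for the Euler equation only, $W^{1,p}(M)$ with $2<p<\infty$. It may also be the subspace of functions of mean zero, since all our perturbations will preserve the mean.

The next lemma is classical. In $H^s$, it follows from the energy method, because $(\theta,h)\mapsto u$ loses no derivative when $r\ge1$, see~\cite[Chapters 16 and 17]{Tay}. In $W^{1,p}$, it follows from the theory of the Euler equation with H\"older continuous vorticity~\cite{Wol}.

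\begin{lem}\label{lem:cauchy}
Each $\theta_0\in\cX$ generates a unique maximal solution of~\eqref{eq:system} on an interval $[0,T^*)$, with $\theta$ locally bounded in $\cX$ and continuous in $L^2$. Moreover:
\begin{enumerate}
\item if $T^*<\infty$, then $\norm{\theta(t)}_\cX+\abs{h(t)}$ is unbounded;
\item if $\theta_0$ is smooth, then the solution is smooth on $[0,T^*)\times M$;
\item the distance in $L^2\times\cH$ between two solutions bounded by $N$ in $\cX\times\cH$ grows at most by a factor $e^{C(N)t}$.
\end{enumerate}
\end{lem}

\begin{defn}
We denote by $\cB_N$ the set of $\theta_0\in\cX$ such that $T^*=\infty$ and $\norm{\theta(t)}_\cX+\abs{h(t)}\le N$ for all $t\ge0$. We denote by $\cB_{N,L}$ the subset on which, in addition, $\norm{D\varphi_t}_{L^\infty}\le L$ for all $t\ge0$.
\end{defn}

Since $\varphi_t$ preserves area, $D\varphi_t$ and its inverse have the same operator norm at each point.

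\subsection{Conjugation of pseudo-differential operators}

Let $\mathcal D^q(M)$ be the group of diffeomorphisms of class $H^q$ which are isotopic to the identity. We will use the two-dimensional case of the conjugation theorem of~\cite{BBCEK}.

\begin{thm}[\cite{BBCEK}]\label{thm:conjugation}
Let $M$ be a closed surface and $A$ a pseudo-differential operator of order $r\ge1$. If $q>2$ and $q\ge r$, then $\varphi\mapsto A_\varphi$ is a smooth map from $\mathcal D^q(M)$ to $\mathcal L(H^q,H^{q-r})$.
\end{thm}

We also recall two facts on oscillating functions. First, in case (I), let $w$ and $\phi$ be fixed smooth functions, with $\phi$ real and $d\phi\ne0$ on $\supp w$. Then, by~\cite{Hor},
\begin{equation}\label{eq:WKB}
e^{-i\lambda\phi}A(we^{i\lambda\phi})=\lambda^ra(d\phi)w+O(\lambda^{r-1})\quad\text{in }C^\infty(M),\qquad\lambda\to\infty.
\end{equation}
Second, let $v$ and $\phi$ depend on $\lambda$. Assume that $\phi$ is real and bounded in $C^n$, that $v$ is bounded, and that $\norm v_{C^j}=o(\lambda^j)$ for $1\le j\le n$. The Leibniz rule and interpolation give
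\begin{equation}\label{eq:packet}
\norm{ve^{i\lambda\phi}}_{H^\sigma}\le\lambda^\sigma\big(C\norm v_{L^2}+o(1)\big),\qquad0\le\sigma\le n,
\end{equation}
where $C$ depends only on $M$, $n$ and a bound for $\abs{d\phi}$ on $\supp v$.

\section{Conjugates of the inertia operator and oscillating functions}
\label{sec:conjugates}

In this section, we extend~\eqref{eq:WKB} to phases which are bounded only in $H^s$. All functions depend on a large parameter $\lambda$, and possibly on other parameters, such as time. Every estimate is uniform in these other parameters.

\subsection{Slow families}

\begin{defn}
A family $w$ of smooth functions on $M$, or on subsets of $M$, is \emph{slow} if there are $m\ge0$ and $0<\kappa<1$ such that $\abs{\nabla^jw}\le C_j\lambda^{m+\kappa j}$ for all $j\ge0$.
\end{defn}

Sums, products and derivatives of slow families are slow. If $w$ is slow and bounded on $M$, then we can take $m=0$ after increasing $\kappa$, by interpolating between $C^0$ and $C^n$ with $n$ large. Smooth functions of such families are therefore slow.

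Fix a closed surface containing $M$, and an extension operator which is bounded on all $H^\sigma$, $\sigma\ge0$. Given $\mu\ge1$, we write $f=f^\flat+f^\sharp$, where $f^\flat$ is obtained by extending $f$, projecting on the eigenvalues $\le\mu^2$ of $-\Delta$, and restricting to $M$. Then
\begin{equation}\label{eq:smoothing}
\norm{f^\sharp}_{H^{\sigma'}}\le C\mu^{\sigma'-\sigma}\norm f_{H^\sigma}\quad(0\le\sigma'\le\sigma),\qquad\Vert f^\flat\Vert_{C^j}\le C_j\mu^{j+2}\norm f_{L^2}.
\end{equation}
If $\mu=\lambda^\kappa$ with $\kappa<1$, and $\norm f_{L^2}$ grows at most like a power of $\lambda$, then $f^\flat$ is slow.

Fix finitely many smooth vector fields $Z_i$, tangent to $\partial M$, which span $T_xM$ at interior points and $T_x\partial M$ at boundary points.

\begin{defn}
A pair $(\phi,w)$ of slow families on $M$ is \emph{admissible} if $\phi$ is real and bounded in $H^s$, and if $\sum_i(\nabla_{Z_i}\phi)^2\ge c_*$ on $\supp w$ for some constant $c_*>0$.
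\end{defn}

The following lemma is proved in Appendix~\ref{sec:appendix}.

\begin{lem}\label{lem:phase}
Let $(\phi,w)$ be admissible.
\begin{enumerate}
\item We have $\int_Mwe^{i\lambda\phi}=O(\lambda^{-n})$ for every $n$.
\item If $w$ is bounded and $\sigma\ge0$, then, for all $f\in H^\sigma$,
\[
\abs{\pair f{we^{i\lambda\phi}}}\le\lambda^{-\sigma}\norm f_{H^\sigma}\big(C\norm w_{L^2}+o(1)\big),
\]
where $C$ depends only on $M$, $\sigma$ and $c_*$.
\end{enumerate}
The same statements hold for integrals over $\partial M$.
\end{lem}

\subsection{The inertia operator on oscillating functions}

\begin{thm}\label{thm:symbol}
Let $(\phi,w)$ be admissible, and suppose that $w$ is within $o(1)$ in $C^0$ of a family which is bounded in $C^1$. Then, uniformly for $\norm f_{H^s}\le1$,
\[
\pair{A^{-1}f}{we^{i\lambda\phi}}=\lambda^{-r}\pair f{\frac w{a(d\phi)}e^{i\lambda\phi}}+o(\lambda^{-s-r}).
\]
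\end{thm}

\begin{proof}
The family $\tilde w:=w/a(d\phi)$ is slow and bounded. Set
\[
E:=\lambda^{-r}A(\tilde we^{i\lambda\phi})-we^{i\lambda\phi},
\]
where, in case (II), $A$ stands for the differential operator $-\Delta$.

In case (II), we have $E=ve^{i\lambda\phi}$ with $(\phi,v)$ admissible and $v=o(1)$. Green's formula gives
\[
\lambda^{-2}\pair f{\tilde we^{i\lambda\phi}}-\pair{A^{-1}f}{we^{i\lambda\phi}}=\pair{A^{-1}f}E-\lambda^{-2}\int_{\partial M}\partial_n(A^{-1}f)\,\tilde we^{i\lambda\phi}.
\]
By Lemma~\ref{lem:phase}, the first term on the right is $o(\lambda^{-s-2})$. The second is $O(\lambda^{-s-5/2})$, since $\partial_nA^{-1}f$ is bounded in $H^{s+1/2}(\partial M)$.

In case (I), the symmetry of $A$ reduces the claim to $\norm E_{H^{-s-r}}=o(\lambda^{-s-r})$. Lemma~\ref{lem:phase} gives $\norm E_{H^{-\sigma}}=O(\lambda^{-\sigma})$ for every $\sigma\ge r$. By interpolation, it is therefore enough to show that
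\begin{equation}\label{eq:E}
\norm E_{H^{q-r}}=o(\lambda^{q-r}),\qquad q:=\lceil r\rceil+2.
\end{equation}
We may argue along a sequence of parameters with $\lambda\to\infty$, and pass to subsequences. Since $H^s$ embeds compactly in $C^{q+1}$, we can assume that $\phi$ converges in $C^{q+1}$ and that $\tilde w$ converges uniformly.

Let $c>0$ be a lower bound for $\abs{d\phi}$ on $\supp w$. Given a small $\eps>0$, choose fixed smooth functions $\phi_*$ and $w_*$ such that $\abs{d\phi_*}\ge c/2$ on $\supp w_*$ and, for large $\lambda$,
\[
\norm{\phi-\phi_*}_{C^{q+1}}+\norm{\tilde w-w_*}_{C^0}\le\eps.
\]
Cutting off $\nabla\phi_*/\abs{\nabla\phi_*}^2$, we get a smooth vector field $Z_*$, bounded in $C^q$ independently of $\eps$, with $\nabla_{Z_*}\phi_*=1$ where $\abs{d\phi_*}\ge c/4$. Let $\zeta(x)$ be the image of $x$ under the flow of $Z_*$ at time $\phi(x)-\phi_*(x)$. Then $\zeta$ is a diffeomorphism, both $\zeta$ and $\zeta^{-1}$ are within $C\eps$ of the identity in $C^q$, and $\phi_*\circ\zeta=\phi$ on $\supp(w_*\circ\zeta)$. With $g:=w_*e^{i\lambda\phi_*}$, we thus have
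\[
A\big((w_*\circ\zeta)e^{i\lambda\phi}\big)=A(g\circ\zeta)=(A_{\zeta^{-1}}g)\circ\zeta.
\]
Theorem~\ref{thm:conjugation} gives $\norm{A_{\zeta^{-1}}-A}_{\mathcal L(H^q,H^{q-r})}\le C\eps$. Applying~\eqref{eq:WKB} and~\eqref{eq:packet} to $g$, we obtain
\[
\norm{\lambda^{-r}A\big((w_*\circ\zeta)e^{i\lambda\phi}\big)-\big((a(d\phi_*)w_*)\circ\zeta\big)e^{i\lambda\phi}}_{H^{q-r}}\le\lambda^{q-r}\big(C\eps+o(1)\big).
\]
The amplitudes $\tilde w-w_*\circ\zeta$ and $w-(a(d\phi_*)w_*)\circ\zeta$ are bounded by $C\eps$. We apply~\eqref{eq:packet} to them, with $\sigma=q$ and $\sigma=q-r$ respectively, and find $\norm E_{H^{q-r}}\le\lambda^{q-r}(C\eps+o(1))$. Since $\eps$ is arbitrary, \eqref{eq:E} follows.
\end{proof}

\section{Boundedness of the Lagrangian flow}
\label{sec:flow}

In this section, we show that a ball of bounded orbits forces a bound on the flow. For the Euler equation, the argument is that of~\cite{Koc,AS}. When $r=1$, the nonlocal term of the linearized equation is not compact, and we control it through its commutators.

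\begin{thm}\label{thm:flow}
Given $N,\delta>0$, there is $L$ with the following property. If $\theta_0$ is smooth and $\cB_N$ contains the closed ball of radius $\delta$ around $\theta_0$, then $\theta_0\in\cB_{N,L}$.
\end{thm}

\begin{proof}
Fix $T>0$, an interior point $x_0$, and a smooth real function $\phi$ with $\abs{d\phi(x_0)}=1$. Let $\chi$ be a smooth real function supported in a small interior neighbourhood of $x_0$, on which $1/2\le\abs{d\phi}\le2$. Let $f_0$ be $\chi\cos(\lambda\phi)$ minus its mean. We perturb $\theta_0$ by a multiple of $f_0$ and let $\lambda\to\infty$.

\emph{The case of $H^s$.} Take $\norm\chi_{L^2}=1$. By~\eqref{eq:packet}, we have $\norm{f_0}_{H^s}\le C_0\lambda^s$ for large $\lambda$, where $C_0$ depends only on $M$ and $s$. Set $\eps:=\delta/(C_0\lambda^s)$. Write $(\theta+\eps f,h+\eps g)$ for the solution with datum $\theta_0+\eps f_0$, and put $v:=X_{A^{-1}f}+g$. Then
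\begin{equation}\label{eq:difference}
D_tf=Pf-\nabla_g\theta-\eps\nabla_vf,\qquad\dot g=B(fu+\theta v+\eps fv),\qquad P:=\nabla_{X_\theta}A^{-1}.
\end{equation}
The operator $P$ is bounded on $L^2$, the operator $P+P^*$ is compact on $L^2$, and $[\nabla_Y,P]$ is bounded on $L^2$ for every smooth vector field $Y$. In case (I), this holds because $P$ has order $1-r\le0$ and $P+P^*=[\nabla_{X_\theta},A^{-1}]$ has order $-r$. In case (II), it holds because $P$ maps $L^2$ to $H^1$ and $H^{-1}$ to $L^2$.

On $[0,T]$, Lemma~\ref{lem:cauchy} gives $\norm f_{L^2}+\abs g=O(1)$, and by assumption
\begin{equation}\label{eq:top}
\norm f_{H^s}\le2NC_0\lambda^s/\delta.
\end{equation}
Hence $\norm f_{H^j}=O(\lambda^j)$ for $j=1,2$, and the terms $\eps\nabla_vf$ and $\eps fv$ are $O(\lambda^{4-s})$ in $H^1$. Without these terms, \eqref{eq:difference} is a linear system, independent of $\lambda$ and well-posed in $L^2\times\cH$. Since $f_0\rightharpoonup0$, it follows that $f(t)\rightharpoonup0$ in $L^2$ and $g(t)\to0$ for each $t$. The energy identity, the compactness of $P+P^*$ and dominated convergence now give
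\begin{equation}\label{eq:L2}
\norm{f(T)}_{L^2}^2=\norm{f_0}_{L^2}^2+o(1)=\tfrac12+o(1).
\end{equation}

Let $Y_t=(\varphi_t)_*Y_0$ be a smooth transported vector field with $\abs{Y_T}\le1$, and set $e:=\lambda^{-1}\nabla_{Y_t}f$. This function is bounded in $L^2$ and tends weakly to zero. Since $\nabla_{Y_t}$ commutes with $D_t$, we have $D_te=Pe+O(\lambda^{-1})$ in $L^2$. The same argument yields
\[
\norm{e(T)}_{L^2}^2=\norm{e(0)}_{L^2}^2+o(1)=\tfrac12\norm{\chi\,d\phi(Y_0)}_{L^2}^2+o(1).
\]
On the other hand, interpolation between~\eqref{eq:top} and~\eqref{eq:L2} gives $\norm{e(T)}_{L^2}\le C(N/\delta)^{1/s}$, with $C$ depending only on $M$ and $s$. Letting $\chi$ concentrate at $x_0$, we get $\abs{d\phi(Y_0)(x_0)}\le2C(N/\delta)^{1/s}$. Since $d\phi(x_0)$ and $Y_T$ are arbitrary, this bounds $D\varphi_T(x_0)^{-1}$ independently of $T$ and $x_0$.

\emph{The case of $W^{1,p}$.} Take $\norm\chi_{L^p}=1$ and $\eps:=\delta/(3\lambda)$. The perturbed vorticities are bounded in $W^{1,p}$ and converge to $\theta$ in $L^2$, uniformly on $[0,T]$. The velocities, and hence the flows, therefore converge in $C^1$. Applying the chain rule to both solutions and subtracting, we obtain
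\[
\norm{\eps\,df_0\circ(D\varphi_T)^{-1}}_{L^p}\le2N+o(1).
\]
In the limit, $\norm{\chi\,d\phi\circ(D\varphi_T)^{-1}}_{L^p}\le CN/\delta$, and we conclude as before.
\end{proof}

\section{Twisting along the level curves}
\label{sec:twist}

In this section, $\cX$ carries the $H^s$ norm. Our aim is the following result.

\begin{thm}\label{thm:twist}
Let $\bar\theta\in\cX$ be smooth and non-constant, and let $\delta,N,L>0$. Then there is a smooth $\theta_0\in\cX\setminus\cB_{N,L}$ with $\norm{\theta_0-\bar\theta}_{H^s}\le\delta$.
\end{thm}

We argue by contradiction and assume, until the end of the section, that every smooth datum in this ball belongs to $\cB_{N,L}$.

\subsection{The perturbation}

By Sard's theorem, the range of $\bar\theta$ contains an interval $I=[y_0-\eta_0,y_0+\eta_0]$ of regular values of both $\bar\theta$ and $\bar\theta|_{\partial M}$. Let $\cA$ be a component of $\bar\theta^{-1}(I)$. Its level curves are either all circles, or all arcs which meet $\partial M$ transversally at their ends. Set $\Gamma:=\RR/\ZZ$ in the first case and $\Gamma:=[0,1]$ in the second. The normalized travel time along $X_{\bar\theta}$ defines a function $\alpha_0$ such that
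\[
(\bar\theta,\alpha_0):\cA\to I\times\Gamma\ \text{ is a diffeomorphism},\qquad\{\bar\theta,\alpha_0\}=\bar\nu(\bar\theta),
\]
with $\bar\nu$ smooth and positive. In these coordinates, the area element is $dy\,d\alpha/\bar\nu(y)$.

We will choose three parameters, in this order: $K$ large, $\eta\in(0,\eta_0/4)$ small and $\lambda$ large. The constants $C,C_1,c_0,c_1$ are independent of these parameters and of time, while $C_K$ may depend on $K$. The symbols $O$ and $o$ refer to $\lambda\to\infty$ with $K$ and $\eta$ fixed, uniformly in time.

Let $\chi$ be a smooth real function supported in $[y_0-\eta,y_0+\eta]$, with $\int\chi^2=1$. Set
\[
\xi(y):=\delta'\lambda^{-s}\chi(y)\cos(\lambda y),\qquad\Xi(y):=y+\xi(y)-\bar\xi,\qquad\theta_0:=\Xi(\bar\theta),
\]
where $\bar\xi=O(\lambda^{-s})$ is the mean of $\xi(\bar\theta)$ over $M$. The coarea formula gives $\norm{\chi(\bar\theta)}_{L^2}\le C$. By~\eqref{eq:packet}, we can thus fix $\delta'>0$, independently of $\eta$, so that $\norm{\theta_0-\bar\theta}_{H^s}\le\delta$ for large $\lambda$. Hence $\theta_0\in\cB_{N,L}$.

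The perturbation is detected by the function $F(y):=\chi(y)e^{i\lambda y}$. Indeed, Taylor's formula gives
\[
\int_\cA F(\theta_0)=\int_I\frac{F+(\xi-\bar\xi)F'}{\bar\nu}\,dy+O(\lambda^{2-2s})=\frac{i\delta'}2\lambda^{1-s}\Big(\int_I\frac{\chi^2}{\bar\nu}\,dy+o(1)\Big).
\]
There is therefore $c_1>0$ such that, for large $\lambda$,
\begin{equation}\label{eq:casimir}
\abs{\int_\cA F(\theta_0)}\ge c_1\lambda^{1-s}.
\end{equation}

\subsection{Coordinates along the flow}

Let $k:=\lceil s\rceil-3$. Then $k>2r+3$, the functions $\theta$ and $u$ are bounded in $C^{k+1}$, and $\Xi$ tends to the identity in $C^{k+1}$. We set
\[
\cA_t:=\varphi_t(\cA),\qquad\cA_t':=\cA_t\cap\{\abs{\theta-y_0}\le\eta_0/2\},\qquad\alpha_t:=\alpha_0\circ\varphi_t^{-1}.
\]
The set $\cA_t$ is a component of $\theta^{-1}(\Xi(I))$. On it, $\{\theta,\alpha_t\}=\nu(\theta)$, where $\nu:=(\Xi'\bar\nu)\circ\Xi^{-1}$ is bounded in $C^k$ and bounded below.

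\begin{lem}\label{lem:charts}
We have $\abs{d\theta}\ge1/C$ on $\cA_t$ and $\sum_i(\nabla_{Z_i}\theta)^2\ge1/C$ on $\cA_t'$. Moreover, there are functions $\tau_t:\Xi(I)\to\RR$, identically zero when $\Gamma=[0,1]$, such that:
\begin{enumerate}
\item with $\beta_t:=\alpha_t-\tau_t(\theta)$, the chart $(\theta,\beta_t):\cA_t\to\Xi(I)\times\Gamma$ and its inverse are bounded in $C^k$;
\item $\tau_t(y_0)=0$ and $\abs{\tau_t'}\le C$;
\item $\norm{\tau_t-\tau_{t'}}_{C^k}\le C(1+\abs{t-t'})$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\varphi_t$ is $L$-Lipschitz, $\abs{d\theta}$ is bounded below on $\cA_t$, and so is the size of the tangential derivative of $\theta$ on $\cA_t\cap\partial M$. If a point of $\cA_t'$ is within a small fixed distance of $\partial M$, then the nearest boundary point lies in $\cA_t$, and the $C^2$ bound on $\theta$ gives the second inequality. At the remaining points, the fields $Z_i$ span the tangent space uniformly.

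We choose a curve $\gamma_t:\Xi(I)\to\cA_t$ with $\theta(\gamma_t(y))=y$ and $\alpha_t(\gamma_t(y_0))=0$. For circles, we take an integral curve of $\nabla\theta/\abs{\nabla\theta}^2$. For arcs, we take the side $\{\alpha_t=0\}\subset\partial M$. In both cases, $\gamma_t$ is bounded in $C^k$. Let $\tau_t$ be the real lift of $\alpha_t\circ\gamma_t$ which vanishes at $y_0$. Since $\abs{d\alpha_t}\le C$, item (2) holds.

The inverse of $(\theta,\beta_t)$ sends $(y,\beta)$ to the image of $\gamma_t(y)$ under the flow of $X_\theta/\nu(\theta)$ at time $\beta\in[0,1]$. It is bounded in $C^k$, and its Jacobian has absolute value $1/\nu$. This proves (1).

If $\abs{t-t'}\le1$, then $\varphi_{t'}\circ\varphi_t^{-1}$ is bounded in $C^k$. In the charts of item (1), this map is $(y,\beta)\mapsto(y,\beta+\tau_t(y)-\tau_{t'}(y))$. This proves (3) for such times, and the general case follows by summation.
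\end{proof}

\subsection{A drifting angle}

On $\cA_t$, we define the speed
\[
c:=\frac{\nu(\theta)}{a(d\theta)}.
\]
Let $\bar c(t,\cdot)$ be its restriction to the curve $\{\theta=y_0\}$, as a function of $\beta_t\in\Gamma$. We view $\bar c(t,\cdot)$ as a periodic function on $\RR$. For circles, the period is $1$. For arcs, we extend $\log\bar c$ to a function of period $2$ by a fixed linear extension operator. By Lemma~\ref{lem:charts} and the positivity of $a$,
\[
\bar c\ge c_0>0,\qquad\norm{\bar c(t,\cdot)}_{C^k}\le C.
\]

Divide the time axis at the points $t_n:=nK\lambda^r$. For $t\in[t_n,t_{n+1}]$, set
\[
\alpha^n:=\alpha_t-\tau_{t_n}(\theta)=\beta_t+(\tau_t-\tau_{t_n})(\theta).
\]
Then $D_t\alpha^n=0$ and $\{\theta,\alpha^n\}=\nu(\theta)$. Lemma~\ref{lem:charts}, with interpolation between items (2) and (3), gives
\begin{equation}\label{eq:alpha}
\abs{c-\bar c(t,\alpha^n)}\le C\abs{\theta-y_0},\qquad\abs{\nabla^j\alpha^n}\le C(K\lambda^r)^{\frac{j-1}{k-1}}\quad(1\le j\le k).
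\end{equation}

Let $W_n(t,\alpha)$ solve, on $[t_n,t_{n+1}]\times\RR$,
\[
\partial_tW_n=\lambda^{-r}\bar c\,\partial_\alpha W_n,\qquad W_n(t_n,\alpha)=\alpha.
\]
By the method of characteristics, $W_n$ is increasing in $\alpha$, and $W_n-\alpha$ has the same period as $\bar c$ and is bounded by $C_K$ in $C^k$. The characteristics move to the left at speed at least $c_0\lambda^{-r}$. If $m_n$ denotes the minimum of $W_n(t_{n+1},\alpha)-\alpha$, we therefore have
\begin{equation}\label{eq:drift}
m_n\ge c_0K,\qquad0\le W_n(t_{n+1},\alpha)-\alpha-m_n\le2.
\end{equation}
The last bound follows from monotonicity and periodicity. It is essential that it does not depend on $K$.

The angle $\vartheta_n:=W_n(t,\alpha^n)$ is well defined modulo $1$ on $\cA_t$. Writing $W_n'$ for $\partial_\alpha W_n(t,\alpha^n)$, we have
\begin{equation}\label{eq:angle}
D_t\vartheta_n=\lambda^{-r}\bar c(t,\alpha^n)W_n',\qquad\{\theta,\vartheta_n\}=\nu(\theta)W_n'.
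\end{equation}

We now replace this angle by a slow one. We use~\eqref{eq:smoothing} with $\mu=\lambda^\kappa$, where $\kappa<1$ is so close to $1$ that
\begin{equation}\label{eq:kappa}
\mu^{3-k}=o(\lambda^{-2r}),\quad\mu^{3-s-r}=o(\lambda^{-r}),\quad\mu^{-2s}=o(\lambda^{-1-s}),\quad\mu^{1-2s-r}=o(\lambda^{-s-r}).
\end{equation}
This is possible because $k>2r+3$ and $s>3$.

\begin{lem}\label{lem:slow-angle}
For $t\in[t_n,t_{n+1}]$, there is a real function $e_n$ on $\cA_t'$ such that
\[
\abs{e_n}+\abs{\nabla e_n}+\abs{\partial_te_n}=o(\lambda^{-r}),
\]
and such that $\Theta_n:=\vartheta_n+e_n$ has slow derivatives $\nabla\Theta_n$ and $\partial_t\Theta_n$.
\end{lem}

\begin{proof}
Fix a cut-off $\varrho(y)$, equal to $1$ for $\abs{y-y_0}\le2\eta_0/3$ and to $0$ for $\abs{y-y_0}\ge3\eta_0/4$. Let $z:=\varrho(\theta)e^{2\pi i\vartheta_n}$ on $\cA_t$, extended by zero. We have $\partial_tz=-\nabla_uz+2\pi i(D_t\vartheta_n)z$. The chain rule and~\eqref{eq:alpha} give
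\[
\norm z_{C^1}+\norm{\partial_tz}_{C^0}\le C_K,\qquad\norm z_{C^k}+\norm{\partial_tz}_{C^{k-1}}\le C_K\lambda^r.
\]
By~\eqref{eq:smoothing}, \eqref{eq:kappa} and the embedding $H^2\subset C^0$,
\[
\norm{z^\sharp}_{C^1}+\norm{\partial_tz^\sharp}_{C^0}=O(\lambda^r\mu^{3-k})=o(\lambda^{-r}).
\]
On $\cA_t'$, where $\abs z=1$, set $e_n:=\frac1{2\pi}\operatorname{Im}\log(1-z^\sharp/z)$. This function satisfies the required bound. Moreover, $2\pi\Theta_n$ is an argument of $z^\flat$. Its derivatives are $\operatorname{Im}(\nabla z^\flat/z^\flat)$ and $\operatorname{Im}((\partial_tz)^\flat/z^\flat)$, which are slow.
\end{proof}

\subsection{An almost conserved quantity}

Set $\phi:=\theta^\flat$. This family is slow and bounded in $H^s$, and $\phi-\theta\to0$ in $C^1$. From now on, $F(\theta)$, $F(\phi)$ and $F'(\phi)$ denote the restrictions of these functions to $\cA_t$, extended by zero. They are smooth and supported in
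\[
\Sigma_t:=\cA_t\cap\{\abs{\theta-y_0}\le2\eta\}\subset\cA_t'.
\]
If $b$ is slow on $\cA_t'$, then Lemma~\ref{lem:charts} shows that $bF(\phi)$ and $bF'(\phi)$ have the form $we^{i\lambda\phi}$ with $(\phi,w)$ admissible.

\begin{lem}\label{lem:linearization}
If $b$ is slow and bounded on $\cA_t'$, then
\[
\pair b{F(\theta)}=\pair\theta{bF'(\phi)}+o(\lambda^{1-s}),\qquad\abs{\pair\theta{bF'(\phi)}}\le\lambda^{1-s}\Big(C\sup_{\Sigma_t}\abs b+o(1)\Big).
\]
\end{lem}

\begin{proof}
Taylor's formula gives
\[
F(\theta)=F(\phi)-\phi F'(\phi)+\theta F'(\phi)+O(\lambda^2|\theta^\sharp|^2).
\]
The first two terms contribute $O(\lambda^{-s})$, by Lemma~\ref{lem:phase}(1). The last one contributes $O(\lambda^2\mu^{-2s})=o(\lambda^{1-s})$. This proves the identity.

Next, $F'(\phi)=i\lambda\big(\chi(\phi)+\chi'(\phi)/(i\lambda)\big)e^{i\lambda\phi}$. The amplitude in parentheses equals $\chi(\theta)+o(1)$, and $\int_{\cA_t}\chi(\theta)^2=\int\chi^2/\nu\le C$. The estimate follows from Lemma~\ref{lem:phase}(2) with $\sigma=s$.
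\end{proof}

The speed $c$ was chosen to produce the cancellation in the next lemma.

\begin{lem}\label{lem:conservation}
For $t\in[t_n,t_{n+1}]$, we have
\[
\abs{\pair{D_t\Theta_n}{F(\theta)}}\le\lambda^{1-s-r}\big(C_K\eta+o(1)\big).
\]
\end{lem}

\begin{proof}
We split
\[
D_t\Theta_n=\lambda^{-r}b+\{\psi^\sharp,\Theta_n\},\qquad b:=\lambda^r\big(\partial_t\Theta_n+\{\psi^\flat,\Theta_n\}+\nabla_h\Theta_n\big).
\]
The function $b$ is slow. We have $\abs{\nabla\Theta_n}\le C_K$ and $\abs{\nabla\psi^\sharp}=O(\mu^{3-s-r})=o(\lambda^{-r})$. Hence, by~\eqref{eq:angle} and Lemma~\ref{lem:slow-angle},
\begin{equation}\label{eq:b}
b=\bar c(t,\alpha^n)W_n'+o(1),\qquad\{\phi,\Theta_n\}=\nu(\theta)W_n'+o(1).
\end{equation}
In particular, $b$ is bounded, and Lemma~\ref{lem:linearization} gives
\begin{equation}\label{eq:first}
\pair{\lambda^{-r}b}{F(\theta)}=\lambda^{-r}\pair\theta{bF'(\phi)}+o(\lambda^{1-s-r}).
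\end{equation}

In the other term, we first replace $F(\theta)$ by $F(\phi)$. The error is
\[
O\big(\lambda\norm{\nabla\psi^\sharp}_{L^2}\norm{\theta^\sharp}_{L^2}\big)=O(\lambda\mu^{1-2s-r})=o(\lambda^{1-s-r}).
\]
Lemma~\ref{lem:phase}(1) then allows us to replace $\psi^\sharp$ by $\psi$. Since $\psi$ vanishes on $\partial M$, an integration by parts gives
\[
\pair{\{\psi^\sharp,\Theta_n\}}{F(\theta)}=-\pair\psi{\{\phi,\Theta_n\}F'(\phi)}+o(\lambda^{1-s-r}).
\]
By~\eqref{eq:b}, we have $\{\phi,\Theta_n\}F'(\phi)=i\lambda we^{i\lambda\phi}$, where $w$ is within $o(1)$ of $\chi(\theta)\nu(\theta)W_n'$. The latter function is bounded in $C^1$. Theorem~\ref{thm:symbol} therefore applies with $f=\theta$, and yields
\begin{equation}\label{eq:second}
\pair{\{\psi^\sharp,\Theta_n\}}{F(\theta)}=-\lambda^{-r}\pair\theta{\frac{\{\phi,\Theta_n\}}{a(d\phi)}F'(\phi)}+o(\lambda^{1-s-r}).
\end{equation}
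On $\Sigma_t$, the relations~\eqref{eq:alpha} and~\eqref{eq:b} give
\[
\abs{b-\frac{\{\phi,\Theta_n\}}{a(d\phi)}}=\abs{\bar c(t,\alpha^n)-c}\,W_n'+o(1)\le C_K\eta+o(1).
\]
It remains to add~\eqref{eq:first} and~\eqref{eq:second}, and to use the estimate of Lemma~\ref{lem:linearization}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
We first estimate the effect of passing from $\Theta_n$ to $\Theta_{n+1}$. At time $t_{n+1}$, define real functions on $\cA'_{t_{n+1}}$ by
\[
d_n:=W_n(t_{n+1},\alpha^n)-\alpha^n,\qquad Q_n:=m_n-d_n-(\tau_{t_{n+1}}-\tau_{t_n})(\theta)+e_{n+1}-e_n.
\]
Modulo $1$, we have $Q_n=m_n+\Theta_{n+1}-\Theta_n$. By~\eqref{eq:drift} and Lemma~\ref{lem:charts}(2), $\abs{Q_n}\le C$. Thus $Q_n$ is slow and bounded, and Lemma~\ref{lem:linearization} gives
\begin{equation}\label{eq:jump}
\abs{\pair{Q_n}{F(\theta)}}\le\lambda^{1-s}\big(C_1+o(1)\big),
\end{equation}
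with $C_1$ independent of $K$ and $\eta$.

Along a particle trajectory, $\alpha^n$ and $\theta$ are constant. On $\cA_0'$, we therefore have
\begin{equation}\label{eq:telescope}
\int_{t_n}^{t_{n+1}}(D_t\Theta_n)\circ\varphi_t\,dt+Q_n\circ\varphi_{t_{n+1}}=m_n+U_{n+1}-U_n,
\end{equation}
where $U_n:=e_n(t_n)\circ\varphi_{t_n}-\tau_{t_n}(\theta_0)$. By Lemma~\ref{lem:charts}(2), which expresses the absence of twisting, the functions $U_n$ are bounded uniformly in $n$.

Multiply~\eqref{eq:telescope} by $F(\theta_0)$ and integrate. Since $\varphi_t$ preserves area, Lemma~\ref{lem:conservation} and~\eqref{eq:jump} give
\[
\abs{m_n\int_\cA F(\theta_0)+\pair{U_{n+1}-U_n}{F(\theta_0)}}\le\lambda^{1-s}\big(C_1+KC_K\eta+o(1)\big).
\]
For fixed $\lambda$, we average over $0\le n<n_0$ and let $n_0\to\infty$. The telescopic terms disappear. Using~\eqref{eq:casimir} and $m_n\ge c_0K$, we arrive at
\[
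c_0c_1K\le C_1+KC_K\eta+o(1).
\]
Choose $K$ with $c_0c_1K>C_1+2$, then $\eta$ with $KC_K\eta\le1$, and finally $\lambda$ large. This is a contradiction.
\end{proof}

\section{Deformation by a small vortex}
\label{sec:vortex}

In this section, we prove the counterpart of Theorem~\ref{thm:twist} for the Euler equation in $W^{1,p}$, where $2<p<\infty$.

\begin{thm}\label{thm:vortex}
Let $\bar\theta\in\cX$ be smooth and constant near an interior point $x_0$, and let $\delta,N,L>0$. Then there is a smooth $\theta_0\in\cX\setminus\cB_{N,L}$ with $\norm{\theta_0-\bar\theta}_{W^{1,p}}\le\delta$.
\end{thm}

\begin{proof}
Fix $\gamma\in(1-2/p,1)$. For small $\ell>0$, choose a smooth function $b_0$ of mean zero, supported in the disc $D(x_0,\ell)$, such that
\[
\abs{b_0}+\ell\abs{\nabla b_0}\le C\ell^\gamma,\qquad\norm{b_0}_{L^2}\ge\ell^{\gamma+1}.
\]
Then $\norm{b_0}_{W^{1,p}}\to0$ as $\ell\to0$. Suppose that $\theta_0:=\bar\theta+b_0$ belongs to $\cB_{N,L}$. We derive a contradiction for small $\ell$. All constants below are independent of $\ell$ and $t$.

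Set $b:=b_0\circ\varphi_t^{-1}$, $\psi_b:=A^{-1}b$ and $m:=\ell^{\gamma+2}$. The function $b$ is supported in $\Omega_t:=D(\varphi_t(x_0),L\ell)$, and $\norm b_{L^1}\le Cm$. Since $\norm b_{L^2}^2\le\norm{\nabla b}_{L^2}\norm{\nabla\psi_b}_{L^2}$ and $\norm{\nabla b}_{L^2}\le C\ell^\gamma$, we have
\begin{equation}\label{eq:energy}
\pair b{\psi_b}=\norm{\nabla\psi_b}_{L^2}^2\ge m^2/C.
\end{equation}
The field $v:=u-X_{\psi_b}$ is divergence-free and bounded in $L^2$. Its vorticity is constant on an interior disc of fixed radius around $\varphi_t(x_0)$. By elliptic regularity, $v$ is bounded in $C^2$ on a smaller disc of fixed radius.

\emph{A local dilation.} Let $\rho:=\ell^{(\gamma+3)/4}$, so that $\ell=o(\rho)$ and $\ell\rho^2=o(m)$. Choose $z_0$ at distance $\rho$ from $x_0$, and let $z_t:=\varphi_t(z_0)$. On $\Omega_t$, the distance to $z_t$ is comparable to $\rho$. In normal coordinates at $z_t$, with area element $j(x)\,dx$, define
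\[
V_t(x):=\frac{2x}{j(x)}\int_0^1\sigma j(\sigma x)\,d\sigma.
\]
Then $\dive V_t=2$. This field depends smoothly on the centre $z_t$, and $j=1+O(\abs x^2)$. If $\mathcal P$ denotes radial parallel transport from $z_t$, we thus have on $\Omega_t$
\[
V_t=x+O(\rho^3),\qquad\nabla V_t=\mathrm{Id}+O(\rho^2),\qquad\partial_tV_t=-\mathcal Pu(z_t)+O(\rho^2).
\]
Taylor's formula gives $[v,V_t]=\nabla_vV_t-\nabla_{V_t}v=\mathcal Pv(z_t)+O(\rho^2)$. The field $\partial_tV_t+[v,V_t]$ is divergence-free, so it equals $X_Q$ on $\Omega_t$ for some function $Q$, and
\[
\abs{\nabla Q}\le\abs{\nabla\psi_b(z_t)}+C\rho^2\le C(m/\rho+\rho^2).
\]
Since $b$ has mean zero, it follows that
\begin{equation}\label{eq:ambient}
\abs{\pair bQ}\le Cm\ell(m/\rho+\rho^2)=o(m^2).
\end{equation}

In the interior of $M$, the Green function $G(x,y)$ differs from $-\frac1{2\pi}\log\dist(x,y)$ by a locally Lipschitz function. The first variation formula for the distance shows that the derivative of $G$ along $(V_t(x),V_t(y))$ equals $-\frac1{2\pi}+O(\rho)$ on $\Omega_t\times\Omega_t$. Symmetrizing in $x$ and $y$, and using again that $b$ has mean zero, we get
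\begin{equation}\label{eq:self}
\pair b{\nabla_{V_t}\psi_b}=O(\rho m^2).
\end{equation}

\emph{The virial identity.} Since $\dive V_t=2$, we have $[X_{\psi_b},V_t]=X_{2\psi_b-\nabla_{V_t}\psi_b}$. Moreover, $\partial_t(\varphi_t^*V_t)=\varphi_t^*(\partial_tV_t+[u,V_t])$. On $D(x_0,\ell)$, we therefore have
\[
\varphi_T^*V_T-V_0=X_{S_T},\qquad S_T:=\int_0^T(2\psi_b-\nabla_{V_t}\psi_b+Q)\circ\varphi_t\,dt.
\]
The bi-Lipschitz bound shows that $\nabla S_T$ is bounded uniformly in $T$. As $b_0$ has mean zero, so is $\pair{b_0}{S_T}$. But \eqref{eq:energy}, \eqref{eq:ambient} and~\eqref{eq:self} give $\pair{b_0}{S_T}\ge Tm^2/C$ when $\ell$ is small. This is a contradiction.
\end{proof}

\section{Generic growth and instability}
\label{sec:generic}

We can now prove the main results, which we formulate for the system~\eqref{eq:system}.

\begin{thm}\label{thm:main}
Let $\cX$ be one of the phase spaces of Section~\ref{sec:notations}, and fix $h(0)$. The set of $\theta_0\in\cX$ such that
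\[
\sup_{0\le t<T^*}\big(\norm{\theta(t)}_\cX+\abs{h(t)}\big)=\infty
\]
is a dense $G_\delta$ subset of $\cX$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:cauchy}(1), the complement of this set is the union of the sets $\cB_N$ over all positive integers $N$. Each $\cB_N$ is closed. Indeed, if a sequence of data in $\cB_N$ converges, then the solutions converge in $L^2\times\cH$, locally uniformly in time, by Lemma~\ref{lem:cauchy}(3). The limit is a global solution, and it satisfies the same bound by weak lower semicontinuity.

Suppose that $\cB_N$ has an interior point. Then it contains a closed ball of some radius $2\delta$ around a smooth, non-constant function $\bar\theta$. In the case of $W^{1,p}$, we may also assume that $\bar\theta$ is constant near an interior point. Indeed, flattening it on a disc of radius $R$ and correcting its mean changes it by $O(R^{2/p})$.

Theorem~\ref{thm:flow} provides $L$ such that every smooth datum within distance $\delta$ of $\bar\theta$ belongs to $\cB_{N,L}$. This contradicts Theorem~\ref{thm:twist} in $H^s$, and Theorem~\ref{thm:vortex} in $W^{1,p}$. Hence every $\cB_N$ is nowhere dense, and Baire's theorem concludes the proof.
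\end{proof}

By Remark~\ref{rem:examples}, this contains both theorems of the introduction. It also gives the instability predicted by Yudovich.

\begin{cor}
No global solution of~\eqref{eq:system} which is bounded in $\cX\times\cH$ is Lyapunov stable in that space. In particular, every steady state has arbitrarily small perturbations with unbounded orbits.
\end{cor}

\begin{proof}
The initial datum of a stable bounded solution would be an interior point of some $\cB_N$.
\end{proof}

\begin{rem}
In $H^s$, $s>10$, Theorem~\ref{thm:main} also covers the Euler equation on a rotating sphere. There, $\theta$ is the absolute vorticity, $B=0$ and $h=-X_{A^{-1}f}$, where $f$ is the Coriolis parameter.
\end{rem}

\appendix

\section{A non-stationary phase estimate}
\label{sec:appendix}

This appendix contains the proof of Lemma~\ref{lem:phase}.

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Let $\varrho$ be a smooth function with $0\le\varrho\le2/c_*$ and $\varrho(y)=1/y$ for $y\ge c_*$. Set
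\[
Z:=\varrho\Big(\sum_i(\nabla_{Z_i}\phi)^2\Big)\sum_i(\nabla_{Z_i}\phi)Z_i.
\]
This vector field is slow and tangent to $\partial M$, it is bounded in terms of $c_*$, and $\nabla_Z\phi=1$ on $\supp w$. Let $\mathcal Tv:=-\dive(vZ)$. Integration by parts produces no boundary term, and gives
\begin{equation}\label{eq:parts}
\int_Mfwe^{i\lambda\phi}=(i\lambda)^{-n}\int_M\mathcal T^n(fw)\,e^{i\lambda\phi},\qquad f\in H^n.
\end{equation}
There are $m$ and $\kappa<1$, independent of $n$, such that $\mathcal T^nw=O(\lambda^{m+\kappa n})$. Taking $f=1$ and $n$ large proves (1).

By interpolation, it suffices to prove (2) when $\sigma=n$ is an integer. Let $\norm f_{H^n}\le1$. Since $w$ and $Z$ are slow and bounded, their derivatives of order $j$ are $O(\lambda^{\kappa j})$ for some $\kappa<1$. Split $f=f^\flat+f^\sharp$ with $\mu=\lambda^{\kappa'}$, where $\kappa<\kappa'<1$. The family $f^\flat w$ is slow, so its contribution is $o(\lambda^{-n})$ by (1). For the other part, the Leibniz rule and~\eqref{eq:smoothing} give
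\[
\norm{\mathcal T^n(f^\sharp w)}_{L^1}\le C\norm w_{L^2}\norm{f^\sharp}_{H^n}+\sum_{j<n}O(\lambda^{\kappa(n-j)})\norm{f^\sharp}_{H^j}\le C\norm w_{L^2}+o(1).
\]
Here $C$ depends only on $M$, $n$ and $\sup\abs Z$. Together with~\eqref{eq:parts}, this proves (2). Since $Z$ is tangent to $\partial M$, the same proof applies on the boundary.
\end{proof}

\end{document}
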